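\documentclass[12pt,fleqn]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\epsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}

\title{A sharp criterion for partial regularity\\ of degenerate elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u$ be a Lipschitz solution of $\dv G(\nabla u)=0$ in $B_1\subset\R^n$, where $G$ is continuous and strictly monotone with modulus $\omega$. We prove, in every dimension, that $\nabla u$ is continuous outside an $\mathcal H^{n-1}$-null set as soon as $\int_0\log\log(1/\omega(t))\,dt<\infty$. For $n\ge4$ this condition is sharp, even for minimizers. Given any modulus which vanishes to infinite order and violates it, we construct a strictly convex $C^1$ integrand with that modulus and a Lipschitz minimizer whose gradient is discontinuous on a set of nearly full measure. We also construct a strictly convex integrand with a Lipschitz minimizer whose gradient is discontinuous at every point. Thus strict convexity alone does not imply partial regularity for scalar autonomous variational problems.
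\end{abstract}

\section{Introduction}

\subsection{Main results}

We study the gradient of Lipschitz solutions $u:B_1\subset\R^n\to\R$ of
\begin{equation}\label{eq:div}
\dv G(\nabla u)=0,
\end{equation}
for a continuous, strictly monotone field $G:\R^n\to\R^n$. The model case is $G=\nabla F$ with $F$ strictly convex. The solutions are then the minimizers of
\begin{equation}\label{eq:var}
\int_{B_1}F(\nabla u)
\end{equation}
for their own boundary values. We call \emph{modulus} a nondecreasing function $\omega:(0,\infty)\to(0,\infty)$, and we set $\omega(0)=0$. Strict monotonicity says that on each ball $\overline B_M$ there is a modulus such that
\begin{equation}\label{eq:mon}
\langle G(\xi)-G(\zeta),\xi-\zeta\rangle\ge\omega(|\xi-\zeta|).
\end{equation}
The \emph{singular set} $\Sigma(u)$ consists of the points $x$ where $\nabla u$ is discontinuous, in the sense that its essential oscillation on $B_r(x)$ does not tend to $0$ with $r$.

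In the plane, Lacombe \cite{Lac} proved that the distance from $\nabla u$ to the set $\mathcal D\cap\mathcal S$, where ellipticity fails both from below and from above, is continuous at each Lebesgue point of $\nabla u$. Lamy and Tione \cite{LT} then showed that $\mathcal H^1(\Sigma(u))=0$. Both results hold for every $G$, and both proofs depend on planar topology. For $n\ge3$ it seems not to have been known whether $\nabla u$ must have even one point of continuity. We show that the answer is governed by the condition
\begin{equation}\label{eq:LL}\tag{LL}
\int_0^1\log^+\log^+\frac1{\omega(t)}\,dt<\infty .
\end{equation}

\begin{theorem}\label{t:reg}
Let $n\ge2$, and let $G$ be continuous and satisfy \eqref{eq:mon} on $\overline B_M$, with a modulus satisfying \eqref{eq:LL}. Let $u:B_1\to\R$ be $M$-Lipschitz, with $\dv G(\nabla u)\in L^\infty(B_1)$. Then $\Sigma(u)$ is exactly the set where $u$ is not differentiable. It contains no Lebesgue point of $\nabla u$, and $\mathcal H^{n-1}(\Sigma(u))=0$.
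\end{theorem}

No upper bound on $\nabla G$ is assumed, and the equation may degenerate on a dense set of gradients. Condition \eqref{eq:LL} holds for all powers of $t$, for $e^{-1/t}$, and for $\exp(-\exp(t^{-\alpha}))$ exactly when $\alpha<1$. In particular it covers every analytic strictly convex integrand.

\begin{corollary}\label{c:analytic}
If $F:\R^n\to\R$ is real analytic and strictly convex, then every Lipschitz minimizer of \eqref{eq:var} satisfies $\mathcal H^{n-2}(\Sigma(u))=0$.
\end{corollary}

The second result is a converse to Theorem \ref{t:reg}.

\begin{theorem}\label{t:sing}
Let $n\ge4$. Let $\omega$ be a modulus which violates \eqref{eq:LL} and such that $\omega(t)=o(t^N)$ as $t\to0$, for every $N$.
\begin{enumerate}
\item[(a)] For every $\eta>0$ there exist a strictly convex $F\in C^1(\R^n)$ and a Lipschitz minimizer $u$ of \eqref{eq:var} with $|B_1\setminus\Sigma(u)|<\eta$.
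\item[(b)] There exist a strictly convex $F:\R^n\to\R$ and a Lipschitz minimizer $u$ of \eqref{eq:var} with $\Sigma(u)=B_1$.
\end{enumerate}
In both cases, every selection $G$ of the subdifferential of $F$ satisfies \eqref{eq:mon} whenever $|\xi-\zeta|$ is small enough.
\end{theorem}

Hence, for $n\geq4$ and among moduli vanishing to infinite order, \eqref{eq:LL} is necessary and sufficient for almost everywhere continuity of the gradient. Part (b) is deduced from an example in dimension three with a bounded right-hand side.

\begin{theorem}\label{t:3d}
Let $\omega$ be as in Theorem \ref{t:sing}. There exist a strictly convex $F\in C^1(\R^3)$, whose gradient satisfies \eqref{eq:mon} for small $|\xi-\zeta|$, and a $1$-Lipschitz function $u$ on $\R^3$ with $|\dv\nabla F(\nabla u)|\le1$, such that the essential range of $\nabla u$ on every nonempty open set is the closed unit ball.
\end{theorem}

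\subsection{Related works}

The planar theory without quantitative ellipticity begins with De Silva and Savin \cite{DSS}. Lacombe and Lamy \cite{LacLam} extended it to monotone fields, and proved $C^1$ regularity when $\mathcal D\cap\mathcal S$ is finite. The result closest to Theorem \ref{t:reg} is \cite[Theorem 1.1]{LT}, which gives the same conclusion for \eqref{eq:div} with $n=2$ and an arbitrary modulus. Its main step is that a solution which is uniformly close to an affine function has a nearly constant gradient. Our Proposition \ref{p:flat} proves this in all dimensions under \eqref{eq:LL}. Lamy and Tione also showed, for all $n$, that $\nabla u$ has vanishing mean oscillation outside an $\mathcal H^{n-1}$-null set. The deduction of Theorem \ref{t:reg} from Proposition \ref{p:flat} follows their scheme.

In higher dimensions, the flatness results of Savin \cite{Savin}, Colombo and Figalli \cite{CF} and Mooney \cite{Mooney} require the equation to be elliptic near the slope of the affine function. Mooney also found a strictly convex functional in $\R^4$ with a Lipschitz minimizer which is singular at one point. Large singular sets are known in other settings: for systems \cite{MS,SS}, for Lagrangians depending on $(x,u)$ \cite{GP}, and for scalar equations treated by convex integration \cite{LY}. That method produces many solutions with the same boundary values, which strict monotonicity forbids.

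Several of our tools are classical. Sup-convolutions are the standard subsolutions of viscosity theory. Gradient bounds with no upper bound on $D^2F$ go back to Fonseca and Fusco \cite{FF}, in the uniformly convex case. The integral \eqref{eq:LL} is that of Levinson's theorem on normal families \cite{Lev}, and it arises here much as in Domar's proof of that theorem \cite{Domar}. The examples use a quasiradial $p$-harmonic function \cite{Aronsson,IM}, barriers built from the Legendre transform as in \cite{Cellina}, and the Baire category method (see \cite{Kirchheim}).

The scope of our results is as follows.
\begin{itemize}
\item Theorem \ref{t:reg} holds in every dimension and allows a bounded right-hand side. We do not claim that $\Sigma(u)$ is closed.
\item Condition \eqref{eq:LL} is sharp for $n\ge4$, and for $n=3$ with a bounded right-hand side. We do not know whether it is needed for \eqref{eq:div} when $n=3$.
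\item The integrand of Theorem \ref{t:sing}(b) is $C^1$ except along one hyperplane. For $C^1$ integrands and zero right-hand side, we obtain a singular set of nearly full measure rather than the whole ball.
\end{itemize}

\subsection{Strategy}

For Theorem \ref{t:reg} we run a De Giorgi iteration without differentiating the equation. The truncation $(\partial_eu-\lambda)_+$ is replaced by $\max_{s\ge0}\{u(x+se)-u(x)-\lambda s\}$, which satisfies a Caccioppoli inequality by monotonicity alone. One step improves a small quantity $a$ to $a^\gamma$, with $\gamma>1$, and raises the level by about $\omega^{-1}(a^{c})$. These increments are summable exactly when \eqref{eq:LL} holds.

The examples show that this loss really occurs. We first work in $\R^3$ and allow a small right-hand side. Along a segment, we replace the integrand by a nearly polyhedral one, made of almost flat \emph{faces} separated by thin \emph{walls}. Moving the gradient inside a face costs almost nothing. Crossing a wall at a small scale changes the flux in the direction $x_1$ abruptly, which creates a large divergence. We absorb it in the other two variables, near a critical point of a $p$-harmonic function with $p<2$, where the derivative of the flux is unbounded. Each crossing takes us from a scale $\e$ to a fixed power of $\e$, and the modulus allows faces of length $\omega^{-1}(\e^C)$. When \eqref{eq:LL} fails, the gradient can therefore travel a fixed distance, starting from an arbitrarily small scale. A fourth variable finally absorbs the right-hand side.

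\subsection{Plan}

Section \ref{s:prelim} fixes the notation and states three lemmas needed for the examples, whose proofs are in the Appendix. Sections \ref{s:loc} and \ref{s:cont} prove Theorem \ref{t:reg} and Corollary \ref{c:analytic}, and do not use these lemmas. In Section \ref{s:wall} we cross one wall, and in Section \ref{s:chain} a chain of walls. Section \ref{s:examples} contains the proofs of Theorems \ref{t:sing} and \ref{t:3d}.

\section{Preliminary results}\label{s:prelim}

\subsection{Basic definitions and notations}

We denote by $\NN^r(S)$ the open $r$-neighborhood of a set $S$, and we write
\[
\E_F(u)=\dv\nabla F(\nabla u),\qquad \Delta_\xi F(p)=F(p+\xi)+F(p-\xi)-2F(p).
\]
We fix an even function $\chi\in C_c^\infty(-1,1)$, equal to $1$ on $[-\frac12,\frac12]$ and nonincreasing on $[0,1]$. For a vector $y$, $\chi(y)$ means $\chi(|y|)$. In $\R^3=\R\times\R^2$, points are written $x=(t,y)$ and gradients $p=(s,q)$. We set $Z_r=(-r,r)\times B_r$ and $\T=\R^3/4\mathbb Z^3$.

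Given $\omega$ as in Theorem \ref{t:sing}, let $\varpi(r)=\min\{\omega(4r),r^2\}$. This modulus also violates \eqref{eq:LL} and vanishes to infinite order. Define
\[
\F=\big\{F\in C^1(\R^3):\ \big|F(p)-|p|^2\big|\le1,\ \ \Delta_\xi F(p)\ge\varpi(|\xi|)\ \text{ for all }p,\xi\big\}.
\]
With the $C^1_{\rm loc}$ topology, $\F$ is completely metrizable. By convexity, locally uniform convergence to an element of $\F$ implies convergence in $\F$. Let $\F_0$ be the set of functions $(1-\theta)F+\theta|p|^2$, with $F\in\F$ smooth and $0<\theta<1$. Mollifying $F-|p|^2$ shows that $\F_0$ is dense in $\F$. Each $F\in\F_0$ satisfies, for some $\theta>0$,
\begin{equation}\label{eq:margin}
\big|F(p)-|p|^2\big|\le1-\theta,\qquad \Delta_\xi F(p)\ge\varpi(|\xi|)+\theta|\xi|^2 .
\end{equation}

\subsection{A planar solution and its corrector}

\begin{lemma}\label{l:planar}
There exist $m\in(1,2)$ and $k\in(2,3)$, with $d:=1-(k-1)(m-1)\in(0,1)$, and functions $v,W\in C^2(\R^2)$, smooth away from $0$ and positively homogeneous of degrees $k$ and $k+d$, with the following properties. Set
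\[
H(q)=|q|^m/m,\qquad \LL w=\dv\big(D^2H(\nabla v)\nabla w\big).
\]
\begin{enumerate}
\item[(i)] The map $\nabla v$ is a diffeomorphism of $\R^2\setminus\{0\}$. On this set $\E_H(v)=0$, $W>0$ and $\LL W=1$.
\item[(ii)] There is $V\in C^2_c(\R^2)$, equal to $v$ near $0$, with $\E_H(V)\in L^\infty(\R^2)$.
\end{enumerate}
\end{lemma}

These objects are fixed from now on, and we also regard $H$ as a function of $p=(s,q)$. Suppose that $|\nabla w|+|y||D^2w|\le\vartheta|y|^{k-1}$ at some point $y\ne0$, with $\vartheta$ small. Taylor's formula on the unit circle and homogeneity give, at that point,
\begin{equation}\label{eq:taylor}
|\E_H(v+w)|\le C\vartheta|y|^{-d},\qquad |\E_H(v+w)-\LL w|\le C\vartheta^2|y|^{-d}.
\end{equation}

\begin{lemma}\label{l:corrector}
There is $C$ such that, for every small $\eta>0$, there exist $\mu_1\in C^\infty(\R^2;[0,1])$ and $w_1\in C^2(\R^2)$, both supported in the ball of radius $\eta^{-C}$, with $\mu_1=1$ on $B_{1/C}$, $|D^2\mu_1|\le\eta^{-C}$, and, for $y\neq0$,
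\[
|\nabla w_1|+|y||D^2w_1|\le C|y|^{k+d-1},\qquad |\LL w_1-\mu_1(\nabla v)|\le\eta .
\]
\end{lemma}

\subsection{The approximation}

For $F\in\F$, the Legendre transform $F^*$ is $C^1$ and strictly convex, and $\nabla F^*=(\nabla F)^{-1}$. Given $p\in\R^3$ and $\Lambda>0$, the functions
\[
\Gamma^\pm(x)=\pm\tfrac3\Lambda\Big[F^*\big(\nabla F(p)\pm\tfrac\Lambda3x\big)-F^*\big(\nabla F(p)\big)\Big]
\]
therefore satisfy
\begin{equation}\label{eq:barrier}
\E_F(\Gamma^\pm)=\pm\Lambda,\qquad \Gamma^\pm(0)=0,\qquad \Gamma^-(x)<p\cdot x<\Gamma^+(x)\ \text{ for }x\ne0 .
\end{equation}
They depend continuously on $F\in\F$, locally uniformly in $x$. These barriers allow us to perturb the integrand while keeping the affine parts of a solution.

\begin{lemma}\label{l:approx}
Let $F_i\to F$ in $\F$, and let $u$ be Lipschitz on $\T$ with $\|\E_F(u)\|_\infty<\Lambda$. There are functions $u_i\to u$ uniformly, with $\Lip u_i\le\Lip u$ and $|\E_{F_i}(u_i)|\le\Lambda$. One can arrange either of the following properties.
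\begin{enumerate}
\item[(i)] If $\nabla u$ is constant on an open set, then on each compact subset of it $u_i=u$ for large $i$.
\item[(ii)] If $F_i\in\F_0$, then $u_i\in C^2(\T)$.
\end{enumerate}
\end{lemma}

\section{Localisation result}\label{s:loc}

In this section $n\geq2$, $M\ge1$, the function $u:B_1\to\R$ is $M$-Lipschitz, and $\sigma:B_1\to\R^n$ satisfies $|\sigma|\le M$ and $|\dv\sigma|\le M$. We assume that, for all $x,x'$ outside a null set,
\begin{equation}\label{eq:pair}
\langle\sigma(x)-\sigma(x'),\nabla u(x)-\nabla u(x')\rangle\ge\omega(|\nabla u(x)-\nabla u(x')|).
\end{equation}
Constants $C$ depend only on $n$ and $M$.

\begin{proposition}\label{p:flat}
Assume \eqref{eq:LL}. For every $\eta>0$ there is $\e=\e(n,M,\omega,\eta)>0$ such that $|u|\le\e$ in $B_1$ implies $|\nabla u|\le\eta$ a.e.\ in $B_{1/2}$.
\end{proposition}

Suppose that $|u|\le\e\le\frac12$, and fix a unit vector $e$. For $\lambda>0$ and $x\in B_{3/4}$ set
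\[
\Psi_\lambda(x)=\max_{0\le s\le1/4}\{u(x+se)-u(x)-\lambda s\}.
\]
This function is $2M$-Lipschitz in $x$ and nonincreasing in $\lambda$, and $0\le\Psi_\lambda\le2\e$.

\begin{lemma}\label{l:cacc}
For $\lambda>8\e$, $\tau>0$ and $0<r<R\le\frac34$,
\[
\int_{B_r}(\partial_eu-\lambda-\tau)_+\le\frac{C}{(R-r)\,\omega(\tau)}\int_{B_R}\Psi_\lambda .
\]
\end{lemma}

\begin{proof}
Let $S\subset[0,\frac14]$ be a finite set containing $0$. For $s\in S$ and $\beta>0$ put
\[
w_s=u(\cdot+se)-u-\lambda s,\qquad\sigma_s=\sigma(\cdot+se)-\sigma,\qquad\pi_s=\frac{e^{\beta w_s}}{\sum_{s'\in S}e^{\beta w_{s'}}}.
\]
We have $\nabla\pi_s=\beta\pi_s\sum_{s'}\pi_{s'}(\nabla w_s-\nabla w_{s'})$. By \eqref{eq:pair}, the field $X_\beta=\sum_s\pi_s\sigma_s$ satisfies
\[
\dv X_\beta=\sum_s\pi_s\dv\sigma_s+\frac\beta2\sum_{s,s'}\pi_s\pi_{s'}\langle\sigma_s-\sigma_{s'},\nabla w_s-\nabla w_{s'}\rangle\ge-2M .
\]
Let $\Psi=\max_{s\in S}w_s\ge0$, and let $\zeta$ be a cutoff function between $B_r$ and $B_R$. Testing with $\zeta\Psi$ gives
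\[
\int\zeta\,X_\beta\cdot\nabla\Psi\le2M\int(\zeta+|\nabla\zeta|)\Psi .
\]
As $\beta\to\infty$, $X_\beta(x)$ tends boundedly to the average of the $\sigma_s(x)$ over those $s$ for which $w_s(x)=\Psi(x)$. Almost everywhere on $\{w_s=\Psi\}$ we have $\nabla w_s=\nabla\Psi$, hence $\sigma_s\cdot\nabla\Psi\ge\omega(|\nabla\Psi|)$. Since $(|\nabla\Psi|-\tau)_+\le2M\omega(|\nabla\Psi|)/\omega(\tau)$, we obtain
\[
\int_{B_r}(|\nabla\Psi|-\tau)_+\le\frac C{(R-r)\,\omega(\tau)}\int_{B_R}\Psi .
\]
The left-hand side is convex in $\nabla\Psi$, hence weakly lower semicontinuous. Letting $S$ increase to a dense set, we get the same inequality for $\Psi_\lambda$.

It remains to check that $\partial_eu-\lambda\le|\nabla\Psi_\lambda|$ a.e. An optimal $s$ in the definition of $\Psi_\lambda(x+he)$ satisfies $s\le2\e/\lambda<\frac14$. For small $h>0$ the value $s+h$ is thus admissible at $x$, and
\[
(u+\Psi_\lambda)(x)\ge(u+\Psi_\lambda)(x+he)-\lambda h .
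\]
Hence $\partial_e(u+\Psi_\lambda)\le\lambda$ a.e.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:flat}]
Replacing $\omega(t)$ by $\min\{\omega(t),t\}$ preserves \eqref{eq:LL}, so we assume $\omega(t)\le t$. Let $\theta=\frac1{4(n+1)}$ and $\gamma=1+\theta$. For small $a>0$ and $j\ge0$, define
\[
a_j=a^{\gamma^j},\qquad\tau_j=2\,\big|\{t>0:\omega(t)<a_j^\theta\}\big| .
\]
Then $\tau_j\ge\omega(\tau_j)\ge a_j^\theta$. If $a^\theta\le\min\{\omega(1),\exp(-1)\}$, we have
\[
\sum_j\tau_j=2\int_0^1\#\{j:\omega(t)<a_j^\theta\}\,dt ,
\]
and the integrand is at most $1+\log^+\log^+(1/\omega(t))/\log\gamma$. It tends to $0$ pointwise as $a\to0$. By \eqref{eq:LL} and dominated convergence, we can fix $a$ so that $\sum_j\tau_j\le\eta/2$ and so that $\sup_j4^ja_j^\theta$ is as small as needed below. Set
\[
\lambda_j=\frac\eta2+\sum_{i<j}\tau_i,\qquad R_j=\frac12+2^{-j-2},\qquad Y_j=\int_{B_{R_j}}\Psi_{\lambda_j},
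\]
and choose $\e<\eta/16$ so small that $Y_0\le a$. We prove by induction that $Y_j\le a_j$.

Assume $Y_j\le a_j$, and let $h\le1$ be the supremum of $\Psi_{\lambda_j}$ on $B_{R_{j+1}}$. By the Lipschitz bound, $\Psi_{\lambda_j}\ge h/2$ on a ball of radius $2^{-j-5}h/M$ contained in $B_{R_j}$. Therefore $h\le C2^ja_j^{4\theta}$. If $x\in B_{R_{j+1}}$ and $s$ is optimal for $\Psi_{\lambda_{j+1}}(x)$, then $0\le\Psi_{\lambda_{j+1}}(x)\le h-\tau_js$. So
\[
s\le s_*:=h/\tau_j\le C2^ja_j^{3\theta}\le2^{-j-4},
\]
and for a.e.\ $x\in B_{R_{j+1}}$,
\[
\Psi_{\lambda_{j+1}}(x)\le\int_0^{s_*}\big(\partial_eu(x+se)-\lambda_j-\tau_j\big)_+\,ds .
\]
Integrate in $x$, and apply Lemma \ref{l:cacc} with $r=R_{j+1}+2^{-j-4}$ and $R=R_j$. This gives
\[
Y_{j+1}\le\frac{C2^js_*}{\omega(\tau_j)}\,Y_j\le C4^ja_j^{1+2\theta}\le a_{j+1}.
\]
Thus $Y_j\to0$, and $\Psi_\eta=0$ on $B_{1/2}$. Hence $\partial_eu\le\eta$ at each point of $B_{1/2}$ where $u$ is differentiable. Since $e$ is arbitrary, the proof is complete.
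\end{proof}

\section{Continuity at Lebesgue points of $\nabla u$}\label{s:cont}

\begin{proof}[Proof of Theorem \ref{t:reg}]
Let $\sigma=G(\nabla u)$ and $f=\dv\sigma$. Condition \eqref{eq:pair} is unchanged if we rescale $u$ or subtract an affine function, and zooming in decreases $\|f\|_\infty$. By Proposition \ref{p:flat}, for every $\eta>0$ there is $\e>0$ such that, for all $B_r(x)\subset B_1$ and all affine $\ell$ with $|\nabla\ell|\le M$,
\begin{equation}\label{eq:scaled}
|u-\ell|\le\e r\ \text{ in }B_r(x)\quad\Longrightarrow\quad|\nabla u-\nabla\ell|\le\eta\ \text{ a.e.\ in }B_{r/2}(x).
\end{equation}
Hence $\Sigma(u)$ contains no point of differentiability. Conversely, a Lipschitz function is differentiable wherever the essential oscillation of its gradient tends to $0$.

By Morrey's inequality and the Lipschitz bound, there is $\kappa(\eta)>0$ such that the hypothesis of \eqref{eq:scaled} holds for some $\ell$ whenever
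\[
O(x,r):=r^{-2n}\int_{B_r(x)}\int_{B_r(x)}|\nabla u(y)-\nabla u(y')|\,dy\,dy'\le\kappa(\eta).
\]
So $x\notin\Sigma(u)$ if $O(x,r)\to0$, which is the case at Lebesgue points.

Let $K\subset B_1$ be compact, and let $\Sigma_\eta$ be the set of $x\in K$ such that the essential oscillation of $\nabla u$ exceeds $2\eta$ on every ball centered at $x$. For these points $O(x,r)>\kappa(\eta)$ for all small $r$. Since $\nabla u$ is bounded, it follows that
\begin{equation}\label{eq:lower}
\int_{B_r(x)}\int_{B_r(x)}\omega(|\nabla u(y)-\nabla u(y')|)\,dy\,dy'\ge c\,r^{2n},
\end{equation}
with $c>0$ independent of $x$ and $r$. Write $D_hg=g(\cdot+h)-g$, and let $\zeta\geq0$ be a cutoff function equal to $1$ near $K$. Testing $\dv D_h\sigma=D_hf$ with $\zeta D_hu$ gives
\[
\int\zeta\,\omega(|D_h\nabla u|)\le M|h|\int\big(|\nabla\zeta||D_h\sigma|+\zeta|D_hf|\big)=o(|h|).
\]
Integrate over $|h|<2r$ and compare with \eqref{eq:lower}. A disjoint family of balls of radius $r$ centered on $\Sigma_\eta$ then has $o(r^{1-n})$ elements. Thus $\mathcal H^{n-1}(\Sigma_\eta)=0$, and $\Sigma(u)$ is a countable union of such sets.
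\end{proof}

\begin{proof}[Proof of Corollary \ref{c:analytic}]
The function $\langle\nabla F(\xi)-\nabla F(\zeta),\xi-\zeta\rangle$ is analytic and vanishes only on the diagonal. By the \L ojasiewicz inequality \cite{BM}, it is at least $c|\xi-\zeta|^N$ on bounded sets. So \eqref{eq:LL} holds. Since $0\le D^2F\le C$ on bounded sets, the same function is also at least $c|\nabla F(\xi)-\nabla F(\zeta)|^2$. Testing $\dv D_h\sigma=0$ with $\zeta^2D_hu$, for a cutoff function $\zeta$, then gives $\sigma=\nabla F(\nabla u)\in W^{1,2}_{\rm loc}$. Consequently $r^{2-n}\int_{B_r(x)}|D\sigma|^2\to0$ for $\mathcal H^{n-2}$-a.e.\ $x$ (see \cite[Section 2.4]{EG}). At such a point, Poincar\'e's inequality and the uniform continuity of $(\nabla F)^{-1}$ on $\nabla F(\overline B_M)$ give $O(x,r)\to0$. Hence $x\notin\Sigma(u)$.
\end{proof}

\section{Crossing a wall}\label{s:wall}

We turn to the examples. The function $\Phi$ below is a smoothing of $s_+$, and represents a wall at $\{s=0\}$.

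\begin{proposition}\label{p:wall}
There is an integer $N\ge2$ such that, for every small $\e>0$, there exists $\Phi\in C^\infty(\R^3)$ with the following properties.
\begin{enumerate}
\item[(a)] $\Phi+\e H$ is convex.
\item[(b)] $\Phi=0$ for $s\le-\e$, and $\partial_s\Phi=1$ for $s\ge\e$.
\item[(c)] $\nabla\Phi=(1,0)$ on $\{s\ge-\e^N,\ |q|\le\e^N\}$.
\end{enumerate}
Moreover, for all $a\in[-1,-\e]$, $b\in\overline B_1\subset\R^2$ and $\kappa\in[0,1]$, there is $u\in C^2(\R^3)$ such that:
\begin{enumerate}
\item[(d)] $u=at+v(y-tb)$ outside a compact subset of $Z_\e$, and $u=v(y)$ in $Z_{\e^N}$.
\item[(e)] In $Z_\e$ we have $a-\e\le u_t\le\e$, $|\nabla_yu|\le\e$, $|D^2u|\le\e^{-N}$ and $|\E_{H+\kappa\Phi}(u)|\le1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set
\[
\ell=\e^5,\qquad\eta=\e^6,\qquad r=\e^{N_1},\qquad\tau=r^{k+d/2}.
\]
The letter $P$ denotes quantities of the form $\e^{-C}$, where $C$ may change from line to line but does not depend on $N_1$ or $\e$. Only finitely many of them occur. We choose $N_1$ so large that $Pr^{d/2}\le\e^2$ for all of them, and then we choose $N$ large in terms of $N_1$.

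\medskip\noindent\textbf{Step 1. The wall.}
With $\mu_1,w_1$ from Lemma \ref{l:corrector}, let $\mu(q)=\mu_1(r^{1-k}q)$ and $w(y)=r^{k+d}w_1(y/r)$. They are supported in $\{|q|\le Pr^{k-1}\}$ and $\{|y|\le Pr\}$ respectively, and
\begin{gather}
|\LL w-\mu(\nabla v)|\le\eta,\qquad|\nabla w|+|y||D^2w|\le C|y|^{k+d-1},\qquad|w|\le Pr^{k+d},\label{eq:w}\\
|D^2\mu|\le Pr^{2-2k},\qquad|\nabla\mu|^2\le Pr^{2-2k}(1-\mu).\label{eq:mu}
\end{gather}
The last bound is the inequality $|\nabla\phi|^2\le2\|D^2\phi\|_\infty\phi$ for the nonnegative function $\phi=1-\mu$.

Fix two smooth probability densities $\alpha,\beta$ on $\R$. The first is supported in $(-2,-1)$. The second is even, positive exactly on $(-3,3)$, and nonincreasing on $[0,3]$. Let $A,\tilde A$ vanish on $(-\infty,-3]$, with
\[
A''=\alpha,\qquad\tilde A''=(1-\eta)\,\alpha(\cdot-3)+\eta\beta .
\]
Note that $\tilde A''\le C\eta$ on $(-\infty,1]$. Define
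\[
\Phi(s,q)=\tau\Big[\mu(q)A(s/\tau)+(1-\mu(q))\tilde A(s/\tau)\Big].
\]
Properties (b) and (c) are immediate.

The function $g=A-\tilde A$ is bounded, and $|g'|\le1$. For $|z|\ge2$ we have $|g'(z)|=\eta\int_{|z|}^\infty\beta\le\beta(z)$, while $\beta\ge c$ on $[-2,2]$. Thus $g'^2\le C\beta\le P\tilde A''$. For $\xi=(\xi_1,\xi')$, Young's inequality and \eqref{eq:mu} give
\begin{align*}
D^2\Phi\,\xi\cdot\xi&=\frac{\mu A''+(1-\mu)\tilde A''}{\tau}\,\xi_1^2+2g'\xi_1\nabla\mu\cdot\xi'+\tau g\,D^2\mu\,\xi'\cdot\xi'\\
&\ge-P\tau r^{2-2k}|\xi'|^2 .
\end{align*}
Outside $\supp\nabla\mu$ we have $D^2\Phi\ge0$. On $\supp\nabla\mu$ we have $D_q^2H\ge(m-1)|q|^{m-2}\ge P^{-1}r^{2-k-d}$. The quotient of the two bounds is $Pr^{3d/2}\le\e$, which proves (a).

\medskip\noindent\textbf{Step 2. The solution.}
Let
\[
z(t)=a+(-a-3\tau)\chi\Big(\frac t{2\ell}\Big)+3\tau\chi\Big(\frac t\ell\Big)-\nu\chi\Big(\frac{8|t|}{\e^3}-3\Big),
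\]
where $\nu\in(0,C\e^2)$ is chosen so that $\int(z-a)=0$. Then $a-C\e^2\le z\le0$. For $|t|\ge\ell$ we have $z\le-3\tau$, and for $|t|\le\ell$ we have $z/\tau=3\chi(t/\ell)-3$. Put
\[
\psi(t)=\int_0^t(z-a),\qquad\varphi(t)=\kappa A'(z(t)/\tau).
\]
The function $\psi$ is supported in $\{|t|<\e^3/2\}$, and $|\psi|\le C\e^5$. The function $\varphi$ is supported in $\{|t|<\ell\}$, and $|\varphi^{(i)}|\le C\ell^{-i}$ for $i\le3$. For $|t|\le\ell/2$ we have $at+\psi=0$ and $\varphi'=0$. Define
\[
u=at+v\Big(y-\big[1-\chi(y/\e)\chi(t/\e^3)\big]tb\Big)+\chi(2y/\e)\psi(t)-\varphi'(t)w(y).
\]
Property (d) holds. In $Z_\e$, the gradient of the second term is $O(\e^{k-1})=o(\e)$. Together with \eqref{eq:w}, this gives the first three bounds of (e).

\medskip\noindent\textbf{Step 3. The equation.}
Choose $r_1=Pr$ so that, for $|y|\ge r_1$, we have $w(y)=0$ and $\supp\mu\subset\{|q|<|\nabla v(y)|/2\}$. We split $Z_\e$ into three regions.

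\smallskip\emph{Region 1: $|t|\ge\e^3/2$ or $|y|\ge\e/2$.} The last two terms of $u$ vanish, and $u_t\le-\e/2<-3\tau$. Hence $\E_\Phi(u)=0$. If $|t|\ge\e^3$ or $|y|\le\e/2$, then $u(t,\cdot)$ is a translate of $v$ plus a constant, so $\E_H(u)=0$. Otherwise \eqref{eq:taylor} applies with $\vartheta=C\e^2$, and $|\E_H(u)|\le C\e^{2-d}$.

\smallskip\emph{Region 2: $|t|\le\e^3/2$ and $r_1\le|y|\le\e/2$.} Here $u=at+v+\chi(2y/\e)\psi$. We have $\E_H(u)=0$ for $|y|\le\e/4$. For $|y|\geq\e/4$, \eqref{eq:taylor} applies with $\vartheta=C\e^{5-k}\le C\e^2$. Moreover $\nabla_yu\notin\supp\mu$, so
\[
\E_\Phi(u)=\tilde A''(u_t/\tau)\,\chi(2y/\e)\,z'/\tau .
\]
The slope $u_t\le0$ is a convex combination of $a$ and $z$. So this expression vanishes for $|t|\ge\ell$, and it is $O(\eta/\ell)=O(\e)$ for $|t|\le\ell$.

\smallskip\emph{Region 3: $|t|\le\e^3/2$ and $|y|\le r_1$.} Here $u=at+\psi+v-\varphi'w$. If $|t|\ge\ell$, both $\E_H(u)$ and $\E_\Phi(u)$ vanish. Let $|t|\le\ell$. By \eqref{eq:w},
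\begin{gather*}
\Big|\frac{u_t-z}\tau\Big|+\Big|\partial_t\frac{u_t-z}\tau\Big|\le Pr^{d/2},\\
|\nabla_yu-\nabla v|+|\nabla_yu_t|\le Pr^{k+d-1},\qquad|D_y^2u|\le Pr^{k-2}.
\end{gather*}
Using \eqref{eq:taylor} with $\vartheta=P|y|^d$, and then \eqref{eq:w}, we get
\begin{equation}\label{eq:cancel}
\E_H(u)=-\varphi'\LL w+O(Pr^d)=-\varphi'\mu(\nabla v)+O(\e).
\end{equation}
Next, with $\mu$ evaluated at $\nabla_yu$ and $A,\tilde A,g$ at $u_t/\tau$,
\[
\E_\Phi(u)=\mu A''\frac{u_{tt}}\tau+(1-\mu)\tilde A''\frac{u_{tt}}\tau+2g'\,\nabla\mu\cdot\nabla_yu_t+\tau g\,D^2\mu:D_y^2u .
\]
By \eqref{eq:mu}, $|\mu(\nabla_yu)-\mu(\nabla v)|\le Pr^d$. So $\kappa$ times the first term equals $\varphi'\mu(\nabla v)+O(Pr^{d/2})$. The second term is $O(\eta/\ell)$, because $u_t/\tau\le1$ and $|u_{tt}|/\tau\le C/\ell$. The third is $O(Pr^d)$, and the fourth is $O(P\tau r^{-k})=O(Pr^{d/2})$. Adding \eqref{eq:cancel}, the main terms cancel.

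\smallskip
We have shown that $|\E_{H+\kappa\Phi}(u)|\le C\e$ at the points of $Z_\e$ where $\nabla_yu\ne0$. The remaining set has at most one point on each plane $\{t=\text{const}\}$, and $\nabla H(\nabla_yu)$ is continuous. Hence the bound also holds in the sense of distributions.
\end{proof}

\section{Moving the gradient along a segment}\label{s:chain}

This is the only section in which the failure of \eqref{eq:LL} is used.

\begin{proposition}\label{p:chain}
Let $F\in\F_0$, let $p_0\ne p_1$ in $\R^3$, and let $\eta>0$. There exist $\tilde F\in\F$ with $|\tilde F-F|\le\eta$, and $u\in C^2(\R^3)$ equal to $p_0\cdot x$ outside a compact subset of $B_1$, such that
\[
|\E_{\tilde F}(u)|\le\eta,\qquad\dist(\nabla u,[p_0,p_1])\le\eta,\qquad|\nabla u(0)-p_1|\le\eta .
\]
\end{proposition}

\begin{proof}
Let $\theta$ be as in \eqref{eq:margin}, and assume $\eta\le\theta$. The first condition in the definition of $\F$ will then follow from $|\tilde F-F|\le\eta$. All other requirements are invariant under translations and rotations of the gradient space. So we take $p_0=0$ and $p_1=(L,0)$ with $L>0$, and we write $S=[p_0,p_1]$. The construction depends on a parameter $\e\to0$. The constants $c,C,\rho,h,t_0$ do not depend on $\e$ or on the index $j$.

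\medskip\noindent\textbf{Step 1. The scales.}
With $N$ from Proposition \ref{p:wall}, set
\[
\e_j=\e^{(N+1)^j}\quad(j\ge0),\qquad\delta_j=\tfrac1{100}\big|\{r>0:\varpi(r)\le\e_{j+2}^4\}\big|\quad(j\ge1).
\]
The sequence $\delta_j$ is nonincreasing, and $\delta_1\to0$ as $\e\to0$. For small $\e$,
\begin{equation}\label{eq:delta}
\varpi(50\delta_j)\le\e_{j+2}^4,\qquad\delta_j\ge\sqrt{\e_{j-1}},\qquad\sum_j\delta_j=\infty .
\end{equation}
The second property holds because $\varpi$ vanishes to infinite order. For the third, $100\sum_j\delta_j$ is the integral in $r$ of $\#\{j:\varpi(r)\le\e_{j+2}^4\}$. This number is at least $\log^+\log^+(1/\varpi(r))/\log(N+1)$ minus a constant depending on $\e$.

Let $s_0=-\delta_1/2$ and $s_j=s_{j-1}+\delta_j$. Let $J$ be the first index with $s_J\ge L$.

\medskip\noindent\textbf{Step 2. The integrand.}
Let $\ell_\sigma$ be the affine function tangent to $F$ at $(\sigma,0)$. Then
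\[
\partial_\sigma\ell_\sigma(s,q)=f(\sigma)\big(s-\sigma+b(\sigma)\cdot q\big),
\]
where $f(\sigma)=F_{ss}(\sigma,0)\ge\theta$ and $b(\sigma)=\nabla_qF_s(\sigma,0)/f(\sigma)$. Fix $\rho\in(0,1)$ with $\rho|b'|\le\frac12$ on $[-1,L+1]$. Put
\[
b_j=b(s_j),\qquad M_j=f(s_j)\delta_j,\qquad z_j(s,q)=s-s_j+b_j\cdot q .
\]
Let $\Phi_j$ be given by Proposition \ref{p:wall} with parameter $\e_j$. For a small $h>0$, define
\[
\Pi=\ell_0+\sum_{j=1}^JM_j\Phi_j(z_j,q)+\sum_{j=1}^J\e_{j+2}(z_j)_-^2+h(z_0)_-^2+h(z_J)_+^2 .
\]
Properties (a) and (b) imply $|\Phi_j-s_+|\le\e_j$. So the first sum is a Riemann sum up to $o(1)$, and $\Pi$ converges locally uniformly as $\e\to0$ to
\[
\Pi_0=\ell_0+\int_0^L(\partial_\sigma\ell_\sigma)_+\,d\sigma+h\big(s+b(0)\cdot q\big)_-^2+h\big(s-L+b(L)\cdot q\big)_+^2 .
\]
For $|q|\le\rho$, the function $\sigma\mapsto s-\sigma+b(\sigma)\cdot q$ is decreasing. The first two terms of $\Pi_0$ then add up to $\max_{0\le\sigma\le L}\ell_\sigma$, which equals $F$ on $S$ and is at most $F-\frac\theta2\dist(\cdot,S)^2$. The last two terms are at most $Ch\dist(\cdot,S)^2$. For small $h$ we thus have
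\begin{equation}\label{eq:below}
\Pi_0=F\ \text{ on }S,\qquad\Pi_0\le F-\tfrac\theta4\dist(\cdot,S)^2\ \text{ in }\NN^\rho(S).
\end{equation}

Let $\zeta\in C_c^\infty(\R^3)$ be nonnegative and equal to $1$ on $\NN^\rho(S)$. Since $H$ is convex and $C^1$, the Hessian of $\zeta H$ is bounded below. We fix $h$ so small that \eqref{eq:below} holds and that $F_1=F+h\zeta H$ satisfies
\begin{equation}\label{eq:F1}
|F_1-F|\le\eta/2,\qquad\Delta_\xi F_1\ge\varpi(|\xi|)+\tfrac\theta2|\xi|^2 .
\end{equation}
Let $\nu=\e+\sup_{\NN^{\sqrt\e}(S)}|\Pi-F|$, which tends to $0$ with $\e$. Let $\varrho$ be a smooth convex function on $\R$, equal to $|\cdot|$ outside $(-\nu,\nu)$. Set
\[
F_2=\Pi+hH+2\nu,\qquad\tilde F=\tfrac12\big(F_1+F_2+\varrho(F_1-F_2)\big)\ \text{ in }\NN^\rho(S),
\]
and $\tilde F=F_1$ elsewhere. By \eqref{eq:below}, $\tilde F\to F_1$ uniformly, and $\tilde F=F_1$ outside $\NN^{\rho/2}(S)$ for small $\e$. In particular $\tilde F\in C^1$ and $|\tilde F-F|\le\eta$. By the choice of $\nu$, we have $\tilde F=F_2$ in $\NN^{\sqrt\e}(S)$.

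\medskip\noindent\textbf{Step 3. The modulus.}
We claim that, for $|q|\le\rho$ and every interval $I$ of length $a\le1$,
\begin{equation}\label{eq:mass}
\int_I\partial_s^2F_2(s,q)\,ds\ge c\,a\,\varpi(2a)^{1/4}.
\end{equation}
Every term of $F_2$ is convex in $s$. The zeros $\sigma_j=s_j-b_j\cdot q$ of the functions $z_j(\cdot,q)$ satisfy $\delta_j/2\le\sigma_j-\sigma_{j-1}\le2\delta_j$. Divide $I$ into consecutive thirds $I_1,I_2,I_3$.

If $I_2\not\subset[\sigma_0,\sigma_J]$, then $I_1$ or $I_3$ lies outside $[\sigma_0,\sigma_J]$. There $\partial_s^2F_2\ge2h$, and \eqref{eq:mass} follows. Otherwise, let $j$ be such that the left endpoint of $I_2$ lies in $[\sigma_{j-1},\sigma_j)$. If $a\le25\delta_j$, then on $I_1$ we have $\partial_s^2F_2\ge2\e_{j+2}\ge\varpi(2a)^{1/4}$, by \eqref{eq:delta}. If $a>25\delta_j$, consider the indices $i\ge j$ with $\sigma_i\in I_2$. They satisfy $2\sum_i\delta_i+2\delta_j\ge a/3$, so $\sum_i\delta_i\ge a/10$. For each of them $[\sigma_i-\e_i,\sigma_i+\e_i]\subset I$, and by (b) the term $M_i\Phi_i$ contributes $M_i\ge\theta\delta_i$ to the integral. This proves \eqref{eq:mass}.

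For small $\e$ we have $\sum_jM_j\e_j\le h/2$, so $F_2-\frac h2H$ is convex by (a). In particular $F_2$ is locally Lipschitz, uniformly in $\e$. Let $\xi=(\xi_1,\xi')$ with $|\xi|\le1$ and $p\pm\xi\in\NN^\rho(S)$. The convexity of $F_2-\frac h2H$ gives $\Delta_\xi F_2(p)\ge c|\xi'|^2$. Applying \eqref{eq:mass} to the interval of length $|\xi_1|$ centered at $s$ gives
\[
\Delta_\xi F_2(p)\ge\Delta_{(\xi_1,0)}F_2(p)-C|\xi'|\ge c\,\xi_1^2\,\varpi(2|\xi_1|)^{1/4}-C|\xi'| .
\]
We use the second bound when $|\xi'|$ is less than a small multiple of $|\xi|^2\varpi(|\xi|)^{1/4}$, and the first one otherwise. In both cases
\[
\Delta_\xi F_2(p)\ge c|\xi|^4\varpi(|\xi|)^{1/2}.
\]
Since $\varpi$ vanishes to infinite order, this is at least $\varpi(|\xi|)$ for $|\xi|\le t_0$, with some $t_0\in(0,\rho/4)$.

In $\NN^\rho(S)$, $\tilde F$ is a convex function of $(F_1,F_2)$ whose two partial derivatives are nonnegative and add up to $1$. Hence $\Delta_\xi\tilde F\ge\min\{\Delta_\xi F_1,\Delta_\xi F_2\}$ there. If $|\xi|\le t_0$, the three points $p,p\pm\xi$ lie either all in $\NN^\rho(S)$ or all outside $\NN^{\rho/2}(S)$. So $\Delta_\xi\tilde F(p)\ge\varpi(|\xi|)$. If $|\xi|\ge t_0$, the same inequality follows for small $\e$ from \eqref{eq:F1} and the uniform convergence $\tilde F\to F_1$. Thus $\tilde F\in\F$.

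\medskip\noindent\textbf{Step 4. The solution.}
Let $T_j(t,y)=(t,y-tb_j)$. Put $\bar s_{-1}=\bar s_0=0$, and $\bar s_j=s_j$ for $j\ge1$. We construct $u_0,\dots,u_{J-1}\in C^2(\R^3)$ such that
\begin{equation}\label{eq:state}
u_j=\bar s_jt+v(y-tb_j)\quad\text{in }T_j^{-1}(Z_{\e_j^N}).
\end{equation}
With $V$ from Lemma \ref{l:planar}, we start from
\[
u_0=\e^k\chi(t/\e)\,V\big((y-tb_0)/\e\big).
\]
This function is supported in $B_{C\e}$. It satisfies \eqref{eq:state}, $|\nabla u_0|\le\e$, $|D^2u_0|\le C$ and, by the homogeneity of $H$, $|\E_H(u_0)|\le C\e^{-d}$.

For $1\le j\le J-1$, let $\hat u_j$ be given by Proposition \ref{p:wall} with parameters $\e_j$, $a=\bar s_{j-1}-s_j$, $b=b_{j-1}-b_j$ and $\kappa=M_j/h$. The set $\Omega_j=T_j^{-1}(Z_{\e_j})$ is contained in $T_{j-1}^{-1}(Z_{\e_{j-1}^N})$, because $\e_j=\e_{j-1}^{N+1}$. Define
\[
u_j=s_jt+\hat u_j\circ T_j\ \text{ in }\Omega_j,\qquad u_j=u_{j-1}\ \text{ elsewhere}.
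\]
By (d), $u_j-u_{j-1}$ has compact support in $\Omega_j$, and \eqref{eq:state} holds. In $\Omega_j$ we have
\begin{equation}\label{eq:shear}
\big(z_j(\nabla u_j),\nabla_yu_j\big)=(\nabla\hat u_j)\circ T_j .
\end{equation}

Set $\Omega_0=\R^3$. By (e), for $0\le j\le J-1$ the set $\nabla u_j(\Omega_j)$ lies in the $C\e_j$-neighborhood of $[\bar s_{j-1},\bar s_j]\times\{0\}\subset S$. On this neighborhood $\tilde F=F_2$, and \eqref{eq:delta} gives the following.
\begin{itemize}
\item For $i>j$, $z_i\le-\delta_{j+1}/2+C\e_j<-\e_i$. So $\Phi_i(z_i,q)=0$ by (b), and $(z_J)_+=0$.
\item For $1\le i<j$, $z_i\ge-C\e_j\geq-\e_i^N$ and $|q|\le\e_i^N$. So $\Phi_i(z_i,q)$ is affine by (c).
\item For $i=0$ and for $i\le j-2$, $z_i>0$. So $(z_i)_-=0$.
\end{itemize}
Hence, on this neighborhood,
\[
\tilde F=hH+M_j\Phi_j(z_j,q)+Q_j,\qquad\Lip(\nabla Q_j)\le C\e_{j+1},
\]
where the middle term is absent if $j=0$. We have $|\E_{Q_j}(u_j)|\le C\e_{j+1}\e_j^{-N}\le1$. For $j\ge1$, \eqref{eq:shear} and the chain rule show that the first two terms contribute $h\,\E_{H+\kappa\Phi_j}(\hat u_j)\circ T_j$, which is bounded by $h$. By induction on $j$, we get $|\E_{\tilde F}(u_{J-1})|\le C\e^{-d}$ in $\R^3$.

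Finally let $u(x)=u_{J-1}(C\e x)/(C\e)$, with $C$ so large that $u$ has compact support in $B_1$. Then $|\E_{\tilde F}(u)|\le C\e^{1-d}$ and $\dist(\nabla u,S)\le C\e$. Also $\nabla u(0)=(s_{J-1},0)$ is within $\delta_1$ of $p_1$. Taking $\e$ small concludes the proof.
\end{proof}

\section{Singular minimizers}\label{s:examples}

\subsection{Gradients with no point of continuity}

\begin{proof}[Proof of Theorem \ref{t:3d}]
Let $X_0$ be the set of pairs $(F,u)\in\F\times C(\T)$ with $\Lip u<1$ and $\|\E_F(u)\|_\infty<1$. Its closure $X$ is nonempty and completely metrizable. By convexity and lower semicontinuity, each $(F,u)\in X$ satisfies
\begin{equation}\label{eq:almost}
\int_\T F(\nabla u)\le\int_\T F(\nabla w)+\int_\T|w-u|\qquad\text{for all Lipschitz }w,
\end{equation}
and therefore $|\E_F(u)|\le1$. For a ball $B\subset\T$, a vector $p$ with $|p|<1$ and $\eta>0$, let
\[
X(B,p,\eta)=\big\{(F,u)\in X:\ |\{x\in B:|\nabla u(x)-p|<\eta\}|>0\big\}.
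\]

This set is open. Indeed, let $(F_i,u_i)\to(F,u)$ in $X$. Apply \eqref{eq:almost} to both pairs with $w=(u+u_i)/2$, and add. We get $\int\varpi(|\nabla u_i-\nabla u|/2)\to0$, so $\nabla u_i\to\nabla u$ in measure.

To see that it is dense, let $(F,u)\in X_0$. By Lemma \ref{l:approx}(ii) we may assume that $F\in\F_0$ and $u\in C^2$. Place the origin at the center of $B$, and let $\ell$ be the affine function tangent to $u$ there. For small $\rho$, take a smooth logarithmic cutoff $\zeta$ with values in $[0,1]$, equal to $0$ near the origin and to $1$ outside $B_\rho$, with $|x||\nabla\zeta|+|x|^2|D^2\zeta|\le\rho$. In $B_\rho$, the function $\tilde u=\ell+\zeta(u-\ell)$ satisfies $\nabla\tilde u=\nabla u(0)+o(1)$ and $D^2\tilde u=\zeta D^2u+o(1)$ as $\rho\to0$. So $\E_F(\tilde u)=\zeta\E_F(u)+o(1)$. We may thus assume that $u$ is affine on a ball $B_{2r}\subset B$, with slope $p_0$ and with $r$ as small as we like.

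Choose $p_1\ne p_0$ with $|p_1|<1$ and $|p_1-p|<\eta$. Proposition \ref{p:chain}, with tolerance $1/i$, gives integrands $F_i\to F$ and functions $\phi_i$. By Lemma \ref{l:approx}(i), there are $u_i\to u$ with $(F_i,u_i)\in X_0$ and $u_i=u$ on $\overline B_r$ for large $i$. Replace $u_i$ in $B_r$ by $u(0)+r\phi_i(x/r)$. For large $i$, this changes $u_i$ by at most $2r$, and it produces a pair in $X_0\cap X(B,p,\eta)$. This proves density.

By Baire's theorem, some pair $(F,u)$ belongs to all the sets $X(B,p,\eta)$ with rational data. The periodic extension of $u$ has the required essential range. Finally, convexity gives
\begin{equation}\label{eq:second}
\langle\nabla F(p+\xi)-\nabla F(p-\xi),\xi\rangle\ge\Delta_\xi F(p),
\end{equation}
and $\varpi(r/4)=\omega(r)$ for small $r$. This yields \eqref{eq:mon}.
\end{proof}

For $F\in\F$ and $g:\R\to\R$ such that $g(z)-z^2$ is convex, define on $\R^n$
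\[
F_g(p)=F(p_1,p_2,p_3)+g(p_4)+p_5^2+\dots+p_n^2 .
\]
Since $\varpi(r)\le r^2$, we have $\Delta_\xi F_g\ge\varpi(|\xi|/2)$. Inequality \eqref{eq:second} also holds for subgradients. So $F_g$ is strictly convex, and it has the modulus required in Theorem \ref{t:sing}.

A Lipschitz function $\varphi$ on an interval of length at most $2$, vanishing at both ends, satisfies $\int|\varphi|\le\int|\varphi'|$. This gives the following observation.

\begin{lemma}\label{l:lift}
Let $w$ be Lipschitz on an open subset $\Omega$ of $\R^3$ or $\T$, with $|\E_F(w)|\le\Lambda$. Assume that $g(z)-g(0)\ge\Lambda|z|$ for all $z$. Then $w(x_1,x_2,x_3)$ minimizes $\int F_g(\nabla\,\cdot\,)$ on $\Omega\times(-1,1)^{n-3}$ for its boundary values.
\end{lemma}

\begin{proof}
By convexity, adding a function $\varphi$ with zero boundary values increases the energy by at least $\int(-\E_F(w)\varphi+\Lambda|\partial_4\varphi|)$, which is nonnegative.
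\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sing}(b)]
Apply Lemma \ref{l:lift} to the pair $(F,u)$ just constructed, with $g(z)=|z|+z^2$.
\end{proof}

\subsection{Differentiable integrands}

To prove part (a) we must remove the corner of $g$. We do so gradually, using singular bumps whose right-hand sides tend to $0$.

\begin{lemma}\label{l:bumps}
There exists $F\in\F$ such that, for every ball $D\subset\R^3$ and every $\Lambda>0$, there is a function $\phi$ with compact support in $D$ satisfying $\frac12<\Lip\phi\le1$ and $\|\E_F(\phi)\|_\infty<\Lambda$.
\end{lemma}

\begin{proof}
By scaling it suffices to treat $D=B_1\subset\T$ and $\Lambda=1/i$, $i\geq1$. For each $i$, the set of $F\in\F$ admitting such a $\phi$ is dense, by Proposition \ref{p:chain} with $p_0=0$ and $|p_1|=\frac34$. It is open by Lemma \ref{l:approx}(i), since $\Lip$ is lower semicontinuous under uniform convergence. Baire's theorem concludes.
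\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sing}(a)]
It is enough to treat $n=4$, since a minimizer extends trivially in the remaining variables. Let $F$ be given by Lemma \ref{l:bumps}. Choose open balls $D_j\subset\T$, $j\ge1$, with disjoint closures, dense union and arbitrarily small total volume. Let $\phi_j$ be given by Lemma \ref{l:bumps} for $D_j$ and $\Lambda=2^{-j}$, and set $u=\sum_j\phi_j$. Then $\Lip u\le1$ and $\E_F(u)=\sum_j\E_F(\phi_j)$. There are points $a_j,a_j'\in D_j$ with
\begin{equation}\label{eq:quot}
u(a_j)-u(a_j')>\tfrac12|a_j-a_j'| .
\end{equation}

Let $g(z)-z^2$ be convex and Lipschitz. Denote by $U_g$ the unique minimizer of $\int F_g(\nabla U)$ on $\T\times(-1,1)$ with $U=u$ on $\{x_4=\pm1\}$. By strict convexity, minimizers obey the comparison principle. Since $|\E_F(u)|\le1$ and $g''\geq2$, the functions $u\pm(1-x_4^2)$ are a supersolution and a subsolution. So $|U_g-u|\le1-x_4^2$. Comparing $U_g$ with its translates, we find that it is $1$-Lipschitz in $(x_1,x_2,x_3)$ and $2$-Lipschitz in $x_4$. By compactness and uniqueness, $U_g$ depends continuously on $g$, for the uniform norms.

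For numbers $\tau_j\in(0,1)$ to be chosen, set
\[
g_J(z)=z^2+\sum_{j=1}^J2^{-j}\sqrt{\tau_j^2+z^2}+2^{-J}|z|,\qquad U_J=U_{g_J}.
\]
We choose the $\tau_j$ inductively so that
\begin{gather}
U_J=u\ \text{ outside }K_J\times[-1,1],\ \text{ for some compact }K_J\subset D_1\cup\dots\cup D_J,\label{eq:ind1}\\
\|U_{J+1}-U_J\|_\infty\le2^{-J-4}\min_{j\le J+1}|a_j-a_j'| .\label{eq:ind2}
\end{gather}
Lemma \ref{l:lift} gives $U_0=u$, which is \eqref{eq:ind1} for $J=0$. Assume \eqref{eq:ind1} for some $J$. As $\tau_{J+1}\to0$ we have $U_{J+1}\to U_J$ uniformly, so \eqref{eq:ind2} holds for small $\tau_{J+1}$.

For $j\le J+1$, take an open ball $D_j'\Subset D_j$ containing $\supp\phi_j$ and $K_J\cap D_j$. There is $\rho>0$ such that $U_J=u=0$ on $\overline B_\rho(x_0)\times[-1,1]$ for every $x_0\in\partial D_j'$. Let $\Gamma^\pm$ be the barriers \eqref{eq:barrier} with $p=0$ and $\Lambda=2^{-J-1}$. By Lemma \ref{l:lift}, they are minimizers for $F_{g_{J+1}}$. If $\tau_{J+1}$ is small, independently of $x_0$, then
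\[
\Gamma^-(\cdot-x_0)\le U_{J+1}\le\Gamma^+(\cdot-x_0)
\]
on the boundary of $B_\rho(x_0)\times(-1,1)$, and hence inside. So $U_{J+1}=0=u$ on $\partial D_j'\times[-1,1]$. Let $K_{J+1}=\bigcup_{j\le J+1}\overline{D_j'}$. Outside $K_{J+1}$ we have $|\E_F(u)|\le2^{-J-1}$. By Lemma \ref{l:lift} and uniqueness, $U_{J+1}=u$ on $(\T\setminus K_{J+1})\times[-1,1]$. This completes the induction.

The uniform limit $g$ of the $g_J$ is $C^1$, so $F_g\in C^1(\R^4)$, and $U_J\to U:=U_g$. On $D_j\times[-1,1]$ we have $U_{j-1}=u$, so \eqref{eq:ind2} gives $|U-u|\le\frac18|a_j-a_j'|$ there. By \eqref{eq:quot},
\[
U(a_j,x_4)-U(a_j',x_4)\ge\tfrac14|a_j-a_j'|\qquad\text{for all $j$ and }x_4 .
\]
Let $E=\T\setminus\bigcup_j\overline{D_j}$. The balls have dense union and their radii tend to $0$, so every neighborhood of a point of $E$ contains some $D_j$. Hence the essential supremum of $|\nabla U|$ is at least $\frac14$ on every neighborhood of every point of $E\times(-1,1)$. On the other hand, $U=0$ on $E\times(-1,1)$ by \eqref{eq:ind1}. So at almost every point of this set, $U$ is differentiable with zero gradient. All these points belong to $\Sigma(U)$. Since $|\T\setminus E|$ is arbitrarily small, the restriction of $U$ to $B_1$ is the required minimizer.
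\end{proof}

\section{Appendix}

\subsection{Appendix A: Proofs of Lemmas \ref{l:planar} and \ref{l:corrector}}

\begin{proof}[Proof of Lemma \ref{l:planar}]
(i) We use the hodograph construction of \cite{Aronsson,IM}. For $l<2$ close to $2$, let $v^*(q)=l^{-1}\rho^l\cos2\vartheta$ in polar coordinates. The map $\nabla v^*$ is $(l-1)$-homogeneous, and on the unit circle it is $C^1$-close to the reflection $(q_1,-q_2)$. It is therefore a diffeomorphism of $\R^2\setminus\{0\}$. Its inverse is $\nabla v$, where $v(y)=y\cdot q-v^*(q)$ for $y=\nabla v^*(q)$. The function $v$ is homogeneous of degree $k=l/(l-1)\in(2,3)$, and $D^2v=(D^2v^*)^{-1}$.

In the polar frame, $D^2H=\rho^{m-2}\operatorname{diag}(m-1,1)$. The diagonal entries of $D^2v^*$ are $l(l-1)v^*/\rho^2$ and $(l-4)v^*/\rho^2$. So $\E_H(v)=0$ provided that $(m-1)(l-4)+l(l-1)=0$. This defines $m\in(1,2)$, and $(k-1)(m-1)=l/(4-l)\in(0,1)$.

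The function $v$ changes sign under rotation by $\pi/2$, so $\LL$ commutes with this rotation. The matrix $D^2H(\nabla v)$ is homogeneous of degree $2-k-d$. Hence, in polar coordinates $(r,\theta)$,
\[
\LL\big(r^{k+d}g(\theta)\big)=a_2g''+a_1g'+a_0g,
\]
with smooth $\frac\pi2$-periodic coefficients which converge uniformly to $(1,0,4)$ as $l\to2$. On $\frac\pi2$-periodic functions, $g\mapsto g''+4g$ is invertible from $C^2$ to $C^0$. For $l$ close to $2$ we thus find a smooth $g$, close to $\frac14$, such that $W=r^{k+d}g$ solves $\LL W=1$.

(ii) Write $v=r^k\phi(\theta)$, and note that $\phi^2+\phi'^2>0$. Let $V_1=R(r)\phi(\theta)$, where $R$ is smooth and positive on $(0,1)$, equal to $r^k$ near $0$, to $\exp(-1/(1-r))$ for $r<1$ near $1$, and to $0$ for $r\ge1$. As $r\uparrow1$ we have $|\nabla V_1|\ge cR$ and $|D^2V_1|\le CR(1-r)^{-4}$. So $|\nabla V_1|^{m-2}|D^2V_1|$ is bounded, and $\nabla H(\nabla V_1)$ is Lipschitz near the unit circle.

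At a critical point of $V_1$ with $0<r<1$, we have $\phi'=0$, hence $|\phi|\ge c$ and $R'=0$. Thus $|V_1|\ge c_0>0$ at all such points. Let $V=\Theta(V_1)$, where $\Theta(0)=0$ and $\Theta'=\chi(\cdot/c_0)^{1/(m-1)}$. Then $V\in C_c^2$, and $V=v$ near $0$. The field $\nabla H(\nabla V)=\chi(V_1/c_0)\nabla H(\nabla V_1)$ is Lipschitz away from $0$, and it is continuous and divergence free near $0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:corrector}]
The function $K=D^2H(\nabla v)\nabla W\cdot\nabla W/W$ is smooth, positive and $0$-homogeneous on $\R^2\setminus\{0\}$. Let $K_0$ be its maximum, and set
\[
\gamma(z)=\exp\Big(-\frac1{K_0}\int_0^z\frac{1-\chi(z')}{z'}\,dz'\Big).
\]
Then $\gamma=1$ on $[0,\frac12]$, and $0\le-K_0z\gamma'\le\gamma\le Cz^{-1/K_0}$. With $R=\eta^{-2K_0}$, let $\gamma_R=\gamma\,\chi(\cdot/R)$ and $w_1=-\int_W^\infty\gamma_R(z)\,dz$. Since $\LL W=1$,
\[
\LL w_1=\gamma_R(W)+KW\gamma_R'(W).
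\]
This function equals $1$ on $\{W\le\frac12\}$ and vanishes on $\{W\ge R\}$. It lies between $-CR^{-1/K_0}\ge-\eta$ and $1$. The smooth function $\Xi(z)=z_+(1-\chi(z/\eta))$ maps $[-\eta,1]$ into $[0,1]$, fixes $0$ and $1$, and satisfies $|\Xi(z)-z|\le\eta$ there. We take $\mu_1=\Xi\circ\LL w_1\circ(\nabla v)^{-1}$. The bounds on supports and derivatives follow from the homogeneity of $v,W,K$, together with $|z^i\gamma_R^{(i)}|\le C$ for $i\le3$ and $|\Xi'|+\eta|\Xi''|\le C$.
\end{proof}

\subsection{Appendix B: Proof of Lemma \ref{l:approx}}

\begin{proof}
Let $j_i(z)=\Lambda|z|$ in case (i), and $j_i(z)=\Lambda\sqrt{i^{-2}+z^2}$ in case (ii). Let $u_i$ minimize
\[
I_u(w)=\int_\T F_i(\nabla w)+j_i(w-u)
\]
over $W^{1,2}(\T)$.

Put $L=\Lip u$. For $h\in\R^3$, the function $\bar u_i=u_i(\cdot+h)+L|h|$ minimizes $I_{\bar u}$, where $\bar u=u(\cdot+h)+L|h|\ge u$. By convexity of $j_i$,
\[
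I_u(\min\{u_i,\bar u_i\})+I_{\bar u}(\max\{u_i,\bar u_i\})\le I_u(u_i)+I_{\bar u}(\bar u_i).
\]
So $\min\{u_i,\bar u_i\}$ also minimizes $I_u$. By strict convexity of $F_i$, $(u_i-\bar u_i)_+$ is constant. It vanishes because $\int(u_i-\bar u_i)\le0$. Thus $\Lip u_i\le L$.

Since $j_i$ is $\Lambda$-Lipschitz, the first variation gives $|\E_{F_i}(u_i)|\le\Lambda$. Combining $I_u(u_i)\le I_u(u)$ with
\[
\int_\T F(\nabla u)\le\int_\T F(\nabla u_i)+\|\E_F(u)\|_\infty\int_\T|u_i-u|,
\]
we get $(\Lambda-\|\E_F(u)\|_\infty)\int|u_i-u|\to0$. By the Lipschitz bound, $u_i\to u$ uniformly.

In case (ii), $u_i$ solves $\E_{F_i}(u_i)=j_i'(u_i-u)$. The right-hand side is Lipschitz, and $F_i$ is smooth and uniformly elliptic on $\overline B_L$. The De Giorgi--Nash and Schauder theorems \cite{GT} give $u_i\in C^2$.

In case (i), let $\nabla u=p$ in a neighborhood of a compact set $K$. Choose $\rho>0$ so that this holds on $\overline B_\rho(x_0)$ for every $x_0\in K$. Let $\Gamma_i^+$ be the barrier \eqref{eq:barrier} for $F_i$, $p$ and $\Lambda/2$, and set $\beta_i=u(x_0)+\Gamma_i^+(\cdot-x_0)$. Then $\beta_i\ge u$ in $B_\rho(x_0)$. For large $i$, independently of $x_0$, we also have $\beta_i>u_i$ on $\partial B_\rho(x_0)$. Let $\varphi=(u_i-\beta_i)_+$ in $B_\rho(x_0)$, extended by $0$. Then
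\[
0\ge I_u(u_i)-I_u(u_i-\varphi)\ge\int\big(\nabla F_i(\nabla\beta_i)\cdot\nabla\varphi+\Lambda\varphi\big)=\frac\Lambda2\int\varphi .
\]
So $\varphi=0$, and $u_i(x_0)\le u(x_0)$. The barrier $\Gamma_i^-$ gives the opposite inequality.
\end{proof}

\end{document}
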